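# Prime power obstructions to the integral Hodge conjecture for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the class of every curve on a very general principally polarized abelian variety of dimension $g$ is divisible by $\operatorname{lcm}(1,2,\dots,\lfloor g/2\rfloor)$. We prove a similar statement in other codimensions. Previously, only squarefree divisors were known.

## 1. Introduction

Let $(X,\Theta)$ be a very general complex principally polarized abelian variety (ppav) of dimension $g$. The integral Hodge classes in $H^{2k}(X,\mathbb Z)$ are the multiples of $\theta_k=[\Theta]^k/k!$. Let $m_k(g)$ be the least positive integer $m$ such that $m\theta_k$ is algebraic, and put $N_g=m_{g-1}(g)$. Clearly $m_k(g)\mid k!$.

**Known results.**

- Engel, de Gaay Fortman and Schreieder [EGFS1] proved that $2\mid m_k(g)$ for $g\ge4$ and $2\le k\le g-1$. This disproved the integral Hodge conjecture for abelian varieties, and gives $N_4=N_5=2$.
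- The same authors [EGFS2] proved that $N_6=6$. They point out the need for techniques that obstruct *prime power* multiples of the minimal class.
- Engel and Schreieder [ES] proved that $m_k(g)$, for $k<g$, is divisible by every prime $p\le (k+1)/2$. To my knowledge this is the strongest previous result.

**New results.**

> **Theorem 1.** Let $q=p^a$ with $p$ prime and $a\ge1$. If $g\ge 2q$ and $2q-p\le k\le g-1$, then $q\mid m_k(g)$. That is, every codimension $k$ cycle on a very general ppav of dimension $g$ has class $m\theta_k$ with $q\mid m$.

> **Corollary 2.** For $1\le k<g$, the integer $\operatorname{lcm}(1,\dots,\lfloor (k+1)/2\rfloor)$ divides $m_k(g)$. In particular,
> $$\operatorname{lcm}(1,2,\dots,\lfloor g/2\rfloor)\ \big|\ N_g .$$
> Thus every positive integer $n$ divides $N_g$ once $g\ge 2n$.

| $g$ | 4–5 | 6–7 | 8–9 | 10–13 | 14–15 | 16–17 | 18–21 |
|---|---|---|---|---|---|---|---|
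| divisor of $N_g$ from [ES] | 2 | 6 | 6 | 30 | 210 | 210 | 210 |
| divisor of $N_g$ from Corollary 2 | 2 | 6 | 12 | 60 | 420 | 840 | 2520 |

The case $q=2$ of Theorem 1 is the main theorem of [EGFS1]. The cases with $a=1$ can also be deduced from [ES] by the elementary reduction in §2. The cases with $a\ge2$ are new, and the bound on $N_g$ improves strictly for every $g\ge8$. The bound equals $N_g$ for $g\le 6$, where $N_g$ is known. We prove no new upper bound.

**Method.** From [EGFS1] we take the idea of using a multiparameter Mumford degeneration and comparing it with dual graphs of curves. The rest of the argument is different, and uses no result of [EGFS1], [EGFS2] or [ES].

The fundamental group of a dual graph is free, so its Hurewicz map is a quasi-isomorphism. If $m\theta_{g-1}$ is algebraic, this yields a section, up to the factor $m$, of the Hurewicz map for all torsion-free quotients of $\mathbb Z^g$ at once. We turn that section into an integral truncation of $m\log(1+x)$ through degree $q$. The coefficient of $x^q$ then forces $q\mid m$.

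## 2. Notation and reduction to two propositions

Fix $q=p^a$ and put $\Lambda=\mathbb Z/q$. We write $A_\Lambda=A\otimes\Lambda$. Chain complexes are graded homologically, so $A[i]$ is $A$ placed in degree $i$. For a small category $\mathcal C$, let $D(\mathcal C)$ be the derived category of covariant functors from $\mathcal C$ to $\Lambda$-modules.

For a pointed simplicial set $K$, let $C(K)$ be its reduced normalized chain complex with coefficients in $\Lambda$. For a group $\pi$ there is a natural surjective chain map, the Hurewicz map
$$h\colon C(B\pi)\longrightarrow \pi^{\rm ab}_\Lambda[1].$$
It is a quasi-isomorphism when $\pi$ is free.

For a nonnegative chain complex $A$ of abelian groups, let $K(A)$ be the associated simplicial abelian group. There is again a natural map $h\colon C(K(A))\to A_\Lambda$. The two maps agree on $BM=K(M[1])$ for an abelian group $M$.

Let $U=\mathbb Z^g$. Let $\mathcal P$ be the poset of direct summands $W\subset U$, including $0$ and $U$, ordered by inclusion. Let $M$ be the functor $M(W)=U/W$ on $\mathcal P$.

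> **Proposition A.** If $m\theta_{g-1}$ is algebraic on a very general ppav of dimension $g$, then there is a morphism $s\colon M_\Lambda[1]\to C(BM)$ in $D(\mathcal P)$ with $h\circ s=m$.

> **Proposition B.** If such a morphism $s$ exists and $g\ge 2q$, then $q\mid m$.

We will use the standard specialization principle: if $m\theta_k$ is algebraic on a very general ppav of dimension $g$, then it is algebraic on every complex ppav of dimension $g$.

**Proof of Theorem 1.** The two propositions give $q\mid N_{2q}$.

Put $k'=\min(k,2q-1)$. Then $2q-p\le k'\le k$ and $2q-k'\le g-k$. Consider a product of ppavs $X'\times X_1\times X_2$, where $X'$ is very general of dimension $2q$ and
$$\dim X_1=k-k',\qquad \dim X_2=(g-k)-(2q-k').$$
Restricting $\theta_k$ to $X'\times X_1\times\{0\}$ and pushing forward to $X'$ gives $\theta_{k'}$. Hence $m_k(g)\theta_{k'}$ is algebraic on $X'$. Intersecting with $\Theta^{2q-1-k'}$ shows that
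$$N_{2q}\ \Big|\ m_k(g)\cdot\frac{(2q-1)!}{k'!}.$$
The last factor is a product of integers strictly between $2q-p$ and $2q$, so it is prime to $p$. Thus $q\mid m_k(g)$. ∎

Corollary 2 follows by applying the theorem to each prime power $q\le (k+1)/2$.

## 3. Descent along proper covers

A cycle on a geometric generic fibre is defined only over a cover of the base, and we have no control over this cover. This section shows that no cover can destroy our obstruction.

Let $\mathcal B$ be the set of subsets of $[n]=\{1,\dots,n\}$, with an arrow $A\to A'$ when $A'\subset A$. Give $\mathcal B$ the topology in which the smallest neighbourhood of $A$ is $\{A':A'\subset A\}$. Sheaves on $\mathcal B$ are then the same as functors on $\mathcal B$.

For a scheme $Y$ over $\mathbb C[z_1,\dots,z_n]$, the map $y\mapsto\{i:z_i(y)=0\}$ is continuous. It gives a morphism of topoi $t_Y\colon Y_{\text{ét}}\to\mathcal B$.

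**Proposition 3.1.** *Let $Y\to\operatorname{Spec}\mathbb C[[z_1,\dots,z_n]]$ be proper and surjective. Let $\phi\colon F\to F'$ be a morphism in $D(\mathcal B)$ between objects whose total homology is finite. If $t_Y^*\phi=0$, then $\phi=0$.*

Let $\mathcal O$ be the henselization of $\mathbb C[z_1,\dots,z_n]$ at the origin, and let $S=\operatorname{Spec}\mathcal O$. Let $S^+$ be the normalization of $S$ in an algebraic closure $\Omega$ of its function field. It is a local scheme, and we call its closed point $o$. For $B\subset[n]$, let $Z_B\subset S^+$ be the closed subscheme $\{z_i=0\text{ for } i\in B\}$. All cohomology in this section is étale.

The proof of part (c) of the next lemma uses Bhatt's observation that the constant sheaf on an absolute integral closure is ind-perverse up to shift [Bh, Prop. 3.10 and Thm. 3.11].

**Lemma 3.2.** *Let $T$ be a normal integral scheme with algebraically closed function field and generic point $\eta$. Let $\Lambda'$ be a finite abelian group.*

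*(a) We have $R\eta_*\Lambda'=\Lambda'$. In particular, $R\Gamma(T,\Lambda')=\Lambda'$.*

*(b) If $T$ is affine and $Z\subset T$ is closed, then $H^i(Z,\Lambda')=0$ for $i>0$.*

*(c) The local cohomology $H^i_{\{o\}}(Z_B,\Lambda)$ vanishes for $i<n-|B|$.*

*Proof.* (a) An affine étale $T$-scheme is a finite disjoint union of normal integral schemes, each with the same function field as $T$. This gives the claim.

(b) By Gabber's affine base change theorem [Ga], $H^i(Z,\Lambda')$ is the cohomology of the henselization of $T$ along $Z$. It is therefore the colimit of the groups $H^i(T',\Lambda')$ over affine étale neighbourhoods $T'$ of $Z$. These vanish for $i>0$ by (a).

(c) By dévissage we may replace $\Lambda$ by $\mathbb F_p$. The scheme $S^+$ is a cofiltered limit of normal affine $n$-dimensional varieties $T_\alpha$, each finite over an étale neighbourhood of $0\in\mathbb A^n$. Let $j\colon T_\alpha^\circ\to T_\alpha$ be a smooth dense affine open subset. Then $Rj_*\mathbb F_p$ lies in ${}^pD^{\ge n}$ for the perverse t-structure.

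Restriction to the zero set of one function takes ${}^pD^{\ge d}$ into ${}^pD^{\ge d-1}$ [BBD, 4.1.10]. So the restriction of $Rj_*\mathbb F_p$ to $\{z_i=0\text{ for }i\in B\}$ lies in ${}^pD^{\ge n-|B|}$. Its cohomology with supports in the finite set $\{z_1=\dots=z_n=0\}$ therefore vanishes in degrees below $n-|B|$.

Now take the colimit over the pairs $(T_\alpha,T_\alpha^\circ)$. The limit of the $T_\alpha^\circ$ is the generic point of $S^+$. Hence the complexes $Rj_*\mathbb F_p$ have colimit $R\eta_*\mathbb F_p=\mathbb F_p$ on $S^+$. Cohomology with these supports commutes with the limit, which proves (c). ∎

For $B\subset A\subset[n]$, put
$$Z_{B,A}=Z_B\cap\{z_i\ne0\text{ for }i\notin A\},\qquad \mathcal K(B,A)=H^0(Z_{B,A},\Lambda).$$
By Lemma 3.2(b), the higher cohomology of $Z_{B,A}$ with coefficients in $\Lambda$ vanishes. There are restriction maps $\mathcal K(B,A)\to\mathcal K(B',A')$ whenever $B\subset B'\subset A'\subset A$.

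**Lemma 3.3.** *There are $\Lambda$-linear forms $\mu_{B,A}\colon\mathcal K(B,A)\to\Lambda$ that send $1$ to $1$ and are compatible with all restriction maps.*

*Proof.* We use descending induction on $|B|$. For $B=[n]$ we have $\mathcal K(B,B)=\Lambda$, and we take the identity.

Let $d=n-|B|\ge1$. For $A\supsetneq B$, define $\mu_{B,A}$ as restriction to $\mathcal K(A,A)$ followed by $\mu_{A,A}$. By induction, restricting instead to $\mathcal K(B',A')$ and applying $\mu_{B',A'}$ gives the same form, for any $B\subsetneq B'\subset A'\subset A$. So the forms defined so far are compatible. It remains to define $\mu_{B,B}$.

Cover $Z_B\setminus\{o\}$ by the $d$ open sets $\{z_i\ne0\}$ with $i\notin B$. The augmented Čech complex has terms
$$\check C^j=\bigoplus_{A\supset B,\ |A|=n-j}\mathcal K(B,A),\qquad 0\le j\le d .$$
It computes $H^*_{\{o\}}(Z_B,\Lambda)$, so it is exact in degree $d-1$ by Lemma 3.2(c). The last differential $\check C^{d-1}\to\mathcal K(B,B)$ has the form
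$$(f_i)_{i\notin B}\longmapsto\sum_i\varepsilon_i\, f_i|_{Z_{B,B}},\qquad \varepsilon_i=\pm1 .$$

Consider the linear form $(f_i)\mapsto\sum_i\varepsilon_i\,\mu_{B,B\cup\{i\}}(f_i)$ on $\check C^{d-1}$. It kills the image of $\check C^{d-2}$, because an element $f\in\mathcal K(B,B\cup\{i,i'\})$ contributes $\mu_{B,B\cup\{i,i'\}}(f)$ twice, with opposite signs. By exactness, the form factors through the image of $\check C^{d-1}$ in $\mathcal K(B,B)$.

Since $\Lambda$ is an injective $\Lambda$-module, it extends to a form $\mu_{B,B}$ on $\mathcal K(B,B)$. This form is compatible with each $\mu_{B,B\cup\{i\}}$, hence with every $\mu_{B,A}$. In particular it sends $1$ to $1$. ∎

**Proof of Proposition 3.1.**

*Step 1: reduction to a proper cover of $S$.* Write $\mathbb C[[z]]$ as the union of its finitely generated $\mathcal O$-subalgebras $\mathcal O'$. For large $\mathcal O'$, the scheme $Y$ descends to a proper surjective $\mathcal O'$-scheme.

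The vanishing of $t^*\phi$ also descends, after enlarging $\mathcal O'$. Indeed, $F$ has a resolution by finite sums of representable functors. So $\operatorname{Hom}(t^*F,t^*F')$ is computed from the cohomology of the open sets $\{z_i\ne0\text{ for }i\notin A\}$, and this commutes with the limit.

By Artin approximation [Ar], there is an $\mathcal O$-algebra map $\mathcal O'\to\mathcal O$. Pulling back along it, we may assume that $Y$ is proper and surjective over $S$, with $t_Y^*\phi=0$.

*Step 2: reduction to $S^+$.* Choose an $\Omega$-point of the generic fibre of $Y$. Let $Y^+$ be the normalization in $\Omega$ of the closure of its image. The map $Y^+\to S$ lifts to $\rho\colon Y^+\to S^+$.

The map $\rho$ is the composite of the integral map $Y^+\to Y\times_SS^+$ and a proper map. So $R\rho_*$ commutes with base change for torsion sheaves. Lemma 3.2(a), applied to both $Y^+$ and $S^+$, gives $R\rho_*\Lambda'=\Lambda'$ for every finite $\Lambda'$. Checking on stalks, we find that
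$$t_{S^+}^*F'\longrightarrow R\rho_*\rho^*t_{S^+}^*F'$$
is an isomorphism. Since $\rho^*t_{S^+}^*\phi=0$, adjunction gives $t_{S^+}^*\phi=0$.

*Step 3: a retraction.* Put $t=t_{S^+}$. By adjunction, it suffices to show that the unit $F'\to Rt_*t^*F'$ has a left inverse.

Let $I_B$ be the constant sheaf $\Lambda$ on the closed subset $\{A:A\supset B\}$ of $\mathcal B$. For any functor $G$ we have
$$\operatorname{Hom}(G,I_B)=\operatorname{Hom}_\Lambda(G(B),\Lambda).$$
So the $I_B$ are injective cogenerators, and $F'$ has an injective resolution $I^\bullet$ whose terms are finite sums of them. A map $I_B\to I_{B'}$ is a multiple of the restriction map if $B\subset B'$, and is zero otherwise.

The sheaf $t^*I_B$ is the constant sheaf on $Z_B$. So $(R^it_*t^*I_B)(A)$ equals $\mathcal K(B,A)$ if $i=0$ and $B\subset A$, and is zero otherwise. Hence $t_*t^*I^\bullet$ represents $Rt_*t^*F'$.

The forms of Lemma 3.3 define retractions $t_*t^*I_B\to I_B$ of the units, and these commute with all maps $I_B\to I_{B'}$. They therefore give a retraction $t_*t^*I^\bullet\to I^\bullet$. ∎

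## 4. Proof of Proposition A

We use three standard facts about degenerations.

**(F1) Character sheaves** [FC, I.2.7 and I.2.10]. A semi-abelian scheme $G$ over a noetherian base has an étale sheaf $\mathbb X(G)$ whose stalks are the character groups of the toric parts of the fibres. This sheaf is additive and contravariant in $G$, and commutes with base change. Over a normal integral base, homomorphisms between generic fibres of semi-abelian schemes extend uniquely.

**(F2) Mumford's construction** ([Mu]; [FC, Ch. III, §§5–7 and 10]). Let $y_1,\dots,y_n\in U^*$ span $U^*\otimes\mathbb Q$, and put
$$b(u,u')=\prod_i z_i^{\,y_i(u)y_i(u')}.$$
The periods $b$ define a semi-abelian scheme $G$ over $\hat S=\operatorname{Spec}\mathbb C[[z_1,\dots,z_n]]$. Its generic fibre is a ppav of dimension $g$, and its closed fibre is the torus with character group $U$. The sheaf $\mathbb X(G)$ is the quotient of the constant sheaf $U$ whose stalk at $x$ is
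$$U/\{u: b(u,u)\text{ is a unit at }x\}.$$
Equivalently, $\mathbb X(G)=t_{\hat S}^*w^*M$, where
$$w\colon\mathcal B\to\mathcal P,\qquad w(A)=\bigcap_{i\in A}\ker y_i .$$

**(F3) Dual graphs** ([BLR, 9.2/8 and 9.4/1]; [FC, III.8]). Let $\mathcal C\to Y$ be a stable one-pointed curve. The dual graph $\Gamma_y$ of a geometric fibre has a base vertex, given by the marked point. Étale locally near $y$, the dual graph of a nearby fibre is obtained from $\Gamma_y$ by contracting the edges whose nodes are smoothed.

These contractions are compatible with composition. So the free groups $\pi_1(\Gamma_y)$ are the stalks of an étale sheaf of groups $\pi$, which near $y$ is a quotient of the constant sheaf $\pi_1(\Gamma_y)$.

The scheme $J=\operatorname{Pic}^0_{\mathcal C/Y}$ is semi-abelian. There are canonical isomorphisms $\mathbb X(J)_y=H_1(\Gamma_y,\mathbb Z)$, compatible with the contractions. Thus $\mathbb X(J)=\pi^{\rm ab}$.

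Now assume that $m\theta_{g-1}$ is algebraic on a very general ppav of dimension $g$.

**Step 1: multiplication by $m$ factors through Jacobians.** This step is classical; see [BL, §§5.4 and 11.6]. Let $X$ be any complex ppav of dimension $g$. Write $m\theta_{g-1}=\sum_j n_j[C_j]$, where the $C_j$ are normalizations of integral curves in $X$. Let $f_j\colon JC_j\to X$ be the induced homomorphism, and let $f_j^\dagger\colon X\to JC_j$ be its dual with respect to the principal polarizations.

On $H_1(X)\cong H^1(X)$, the endomorphism $f_jf_j^\dagger$ is given by cap product with $[C_j]$, while the minimal class gives the identity. Hence
$$\sum_j n_j\,f_jf_j^\dagger=m. \tag{1}$$

**Step 2: the obstruction class.** Put $F=\ker(h\colon C(BM)\to M_\Lambda[1])$, and let
$$\delta\colon M_\Lambda[1]\longrightarrow F[1]$$
be the connecting morphism in $D(\mathcal P)$. The required $s$ exists if and only if $m\delta=0$. Each $F(W)$ has finite total homology, namely the groups $H_i(U/W,\Lambda)$ for $2\le i\le g$.

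**Step 3: $w^*(m\delta)=0$ for every $w$ as in (F2).** The algebraic closure of the function field of $\hat S$ is abstractly isomorphic to $\mathbb C$. So a relation (1) holds on the geometric generic fibre of $G$.

Choose a marked point on each $C_j$. These curves have positive genus, so they become stable pointed curves. The moduli stacks of stable pointed curves are proper and admit finite surjections from schemes [LMB, 16.6]. Taking the closure of a graph and normalizing, we obtain a normal integral scheme $Y$, proper and surjective over $\hat S$, with two properties:

- all the data in (1) are defined over the function field of $Y$;
- each $C_j$ extends to a stable one-pointed curve over $Y$.

By (F1), the homomorphisms in (1) extend over $Y$. Put $\mathcal M=\mathbb X(G_Y)=t_Y^*w^*M$. Applying $\mathbb X$ and using (F3), we get sheaves of groups $\pi_j$ with free stalks, and maps
$$\mathcal M\xrightarrow{\ \alpha_j\ }\pi_j^{\rm ab}\xrightarrow{\ \beta_j\ }\mathcal M,\qquad \sum_j\beta_j\alpha_j=m .$$

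The Hurewicz map of $\pi_j$ is a quasi-isomorphism of complexes of sheaves, because it is one on stalks. In the derived category of étale sheaves of $\Lambda$-modules on $Y$, we can therefore form
$$s_j\colon\ \mathcal M_\Lambda[1]\xrightarrow{\ \alpha_j\ }(\pi_j^{\rm ab})_\Lambda[1]\xrightarrow{\ h^{-1}\ }C(B\pi_j)\longrightarrow C(B\mathcal M).$$
The last map is induced by $\pi_j\to\pi_j^{\rm ab}\xrightarrow{\beta_j}\mathcal M$. Naturality of $h$ gives $h\circ s_j=\beta_j\alpha_j$, so $h\circ\sum_js_j=m$.

The complex $C(B-)$ commutes with pullback of sheaves. Hence $t_Y^*w^*(m\delta)=0$. Proposition 3.1 now gives $w^*(m\delta)=0$.

**Step 4: $m\delta=0$.** Let $\mathcal P'\subset\mathcal P$ be a finite subposet. Choose $y_1,\dots,y_n$ spanning $U^*\otimes\mathbb Q$ such that each $W\in\mathcal P'$ is the common kernel of those $y_i$ that vanish on it. Then $W\mapsto\{i:y_i|_W=0\}$ is a functor $\mathcal P'\to\mathcal B$, and its composite with $w$ is the inclusion of $\mathcal P'$. By Step 3, $m\delta$ vanishes on $\mathcal P'$.

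Each $M_\Lambda(W)$ is free over $\Lambda$. So for any subposet $\mathcal P'$, the complex $R\operatorname{Hom}_{\mathcal P'}(M_\Lambda,F)$ is the total complex of
$$\prod_{W_0<\dots<W_i\text{ in }\mathcal P'}\operatorname{Hom}_\Lambda\big(M_\Lambda(W_0),F(W_i)\big),\qquad 0\le i\le g .$$

Exhaust the countable poset $\mathcal P$ by an increasing sequence of finite subposets. The complex for $\mathcal P$ is the inverse limit of the complexes for these subposets. The transition maps are surjective, and the homology groups at each finite stage are finite. So the $\varprojlim^1$ term in the Milnor sequence vanishes. A class that vanishes on every finite subposet is therefore zero, and $m\delta=0$. ∎

## 5. A general position lemma

From now on let $R=\mathbb Z_{(p)}$, and replace $U$ by $R^g$. This changes neither the poset $\mathcal P$ of direct summands nor the functor $M_\Lambda$. A morphism $s$ as in Proposition A gives one in the new setting, by composition with $C(BM)\to C(B(M\otimes R))$.

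Let $\mathcal F$ be the category of finitely generated free $R$-modules and all linear maps. Let $L$ be the functor $L(V)=V_\Lambda$ on $\mathcal F$.

For a functor $G$ on a poset $\mathcal Q$, the homology $H_*(\mathcal Q;G)$ is that of the complex
$$C_i(\mathcal Q;G)=\bigoplus_{Q_0<\dots<Q_i}G(Q_0).$$
If $G$ is a complex of functors, we take the total complex.

For $V\in\mathcal F$, put $E=V\oplus U$. Let $\mathcal Q(V)$ be the poset of submodules $Q\subset E$ that project isomorphically onto a direct summand $W$ of $U$. Thus $Q$ is the graph of a linear map $f\colon W\to V$, and $E/Q$ is free.

**Proposition 5.1.** *We have $H_i\big(\mathcal Q(V);\,Q\mapsto L(E/Q)\big)=0$ for $i<g$.*

The proof uses a general position complex, of the kind familiar from homological stability. Let $\bar W$ be an $\mathbb F_p$-vector space of dimension $d$. Let $E_1,\dots,E_r$ be sets, each with a surjection onto an affine space under $\bar W$.

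Consider products $\sigma_1\times\dots\times\sigma_r$ of simplices $\sigma_j=\{x_{j0},\dots,x_{jd_j}\}\subset E_j$. Call such a product *independent* if the differences $\bar x_{ji}-\bar x_{j0}$, for all $j$ and all $i\ge1$ together, are linearly independent in $\bar W$. The independent products form a cell complex $\mathcal A(E_1,\dots,E_r)$.

**Lemma 5.2.** *The reduced homology of $\mathcal A(E_1,\dots,E_r)$ vanishes in degrees below $d$.*

*Proof.* For $r=1$, this is the independence complex of a matroid of rank $d+1$. On a finite ground set such a complex is a wedge of $d$-spheres up to homotopy [Bj]. The general case follows by taking the union over finite spanning subsets.

For $r>1$, projection to the first factor gives a surjection of cellular chain complexes
$$C_*(\mathcal A(E_1,\dots,E_r))\longrightarrow C_*(\mathcal A(E_1)).$$
Filter its kernel by $e=\dim\sigma_1$. The graded pieces are sums, over $\sigma_1$, of reduced chain complexes of $\mathcal A(E_2,\dots,E_r)$, shifted by $e$. Here the latter complex is formed with respect to the quotient of $\bar W$ by the differences of $\sigma_1$, which has dimension $d-e$.

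By induction on $r$, the kernel has homology only in degrees $\ge e+(d-e)=d$. The lemma now follows from the case $r=1$. ∎

**Proof of Proposition 5.1.** For $r\ge1$, let $G_r$ be the functor on $\mathcal F$ given by the augmentation ideal
$$G_r(V')=\ker\big(\Lambda[(V')^r]\to\Lambda\big).$$
By Yoneda's lemma, every functor on $\mathcal F$ that vanishes at $0$ is a quotient of a direct sum of the $G_r$. So $L$ has a left resolution by such sums. It therefore suffices to prove the proposition with $G_r$ in place of $L$.

Let $\mathcal Y$ be the poset of cosets $c=x+Q^r\subset E^r$, with $Q\in\mathcal Q(V)$, ordered by inclusion. Put $\operatorname{rk}c=\operatorname{rk}Q$. Then
$$C_*\big(\mathcal Q(V);\Lambda[(E/Q)^r]\big)=C_*(\mathcal Y;\Lambda).$$
The poset $\mathcal Q(V)$ is contractible, since it has the least element $0$. So we must show that $\tilde H_i(\mathcal Y;\Lambda)=0$ for $i<g$.

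Let $\mathcal A=\mathcal A(E,\dots,E)$, with $r$ factors, formed using the surjection $E\to U/pU$. For $c\in\mathcal Y$, let $\mathcal A(c)$ be the subcomplex of cells all of whose vertices lie in $c$. Lemma 5.2 gives
$$\tilde H_i(\mathcal A)=0\ \text{ for } i<g,\qquad \tilde H_i(\mathcal A(c))=0\ \text{ for } i<\operatorname{rk}c. \tag{2}$$
For the second statement we apply the lemma with $\bar W=W/pW\subset U/pU$.

We construct augmentation-preserving chain maps between $\mathcal Y$ and $\mathcal A$ in both directions.

A chain $c_0<\dots<c_i$ in $\mathcal Y$ has $\operatorname{rk}c_i\ge i$. So (2) allows us to construct, by induction on $i$, a chain map $\psi\colon C_*(\mathcal Y)\to C_*(\mathcal A)$ that sends this chain into $C_i(\mathcal A(c_i))$.

Conversely, let $\sigma$ be a cell of $\mathcal A$. Its differences $x_{ji}-x_{j0}\in E$ are independent in $U/pU$. Since $R$ is local, they span an element of $\mathcal Q(V)$. So there is a least coset $c(\sigma)\in\mathcal Y$ containing the vertices of $\sigma$. The posets $\mathcal Y_{\le c}$ are contractible, so there is a chain map $\chi\colon C_*(\mathcal A)\to C_*(\mathcal Y)$ that sends $\sigma$ into $C_*(\mathcal Y_{\le c(\sigma)})$.

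Both $\chi\psi$ and the identity send $c_0<\dots<c_i$ into $C_*(\mathcal Y_{\le c_i})$. By the acyclic carrier theorem they are chain homotopic. Thus $\tilde H_i(\mathcal Y)$ is a direct summand of $\tilde H_i(\mathcal A)$, which vanishes for $i<g$. ∎

## 6. Proof of Proposition B

For $V\in\mathcal F$, let $I\subset\Lambda[V]$ be the augmentation ideal, and consider the Passi functor
$$P(V)=I/I^{q+1}.$$
We have $P(0)=0$, and there is a natural projection $P\to I/I^2=L$.

A basis $e_1,\dots,e_n$ of $V$ gives an isomorphism
$$\Lambda[V]/I^{q+1}\cong\Lambda[x_1,\dots,x_n]/(x_1,\dots,x_n)^{q+1},\qquad [e_i]\mapsto1+x_i. \tag{3}$$
To see this, note that in both rings the units of augmentation $1$ form a group killed by a power of $p$. A homomorphism from $V$ to such a group is determined by, and can be freely prescribed on, a basis.

Let $T(V)$ be the normalized chain complex of the simplicial module $P(K(V[2]))$. The assignment $[v]\mapsto[v]-1$ factors the Hurewicz map naturally as
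$$C(K(V[2]))\longrightarrow T(V)\xrightarrow{\ \bar h\ }L(V)[2].$$

**Step 1: $T$ vanishes in degrees above $2q$.** This is the degree bound of Dold and Puppe [DP]. We have $K(V[2])=V\otimes\tilde{\mathbb Z}[S^2]$, where $S^2=\Delta^2/\partial\Delta^2$. In degree $i$, this is a sum of copies of $V$ indexed by the monotone surjections $\{0,\dots,i\}\to\{0,1,2\}$.

By (3), $P$ of this sum is spanned by monomials, each involving at most $q$ of these surjections. Each surjection has exactly two jumps. If $i>2q$, there is thus some $j$ such that all the surjections in a given monomial take equal values at $j$ and $j+1$. The monomial then lies in the image of the $j$-th degeneracy map, so it is zero in the normalized complex.

**Step 2: there is a morphism $\sigma\colon L[2]\to T$ in $D(\mathcal F)$ with $\bar h\circ\sigma=m$.**

Let $M'(W)$ be the complex $W\hookrightarrow U$, placed in degrees $2$ and $1$. The map $M'\to M[1]$ induces quasi-isomorphisms $M'_\Lambda\to M_\Lambda[1]$ and $C(K(M'))\to C(BM)$, compatible with $h$. So we may regard $s$ as a morphism
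$$s\colon M'_\Lambda\longrightarrow C(K(M'))\quad\text{in }D(\mathcal P),\qquad h\circ s=m .$$

For a complex $G$ of functors on $\mathcal P$, pull $G$ back along the projection $\mathcal Q(V)\to\mathcal P$ and put
$$\Phi(G)(V)=C_*(\mathcal Q(V);G).$$
The poset $\mathcal Q(V)$ is functorial in $V$ over $\mathcal P$: a map $V\to V'$ acts by composition with $f\colon W\to V$. The construction $\Phi$ is additive and preserves quasi-isomorphisms. So it defines a functor $\Phi\colon D(\mathcal P)\to D(\mathcal F)$.

If $Q\in\mathcal Q(V)$ is the graph of $f\colon W\to V$, then $f$ defines a chain map $M'(W)\to V[2]$. These chain maps are compatible with inclusions of the $Q$, and are natural in $V$. They give a commutative square of complexes of functors on $\mathcal F$:
$$
\begin{array}{ccc}
\Phi\big(C(K(M'))\big)&\xrightarrow{\ \ \gamma\ \ }&T\\[2pt]
{\scriptstyle\Phi(h)}\big\downarrow\quad&&\quad\big\downarrow{\scriptstyle\bar h}\\[2pt]
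\Phi(M'_\Lambda)&\xrightarrow{\ \ \epsilon\ \ }&L[2].
\end{array}
$$

The cone of $M'(W)_\Lambda\to L(V)[2]$ is the complex $Q_\Lambda\hookrightarrow E_\Lambda$ in degrees $3$ and $2$. It is naturally quasi-isomorphic to $L(E/Q)[2]$. Since $\mathcal Q(V)$ is contractible,
$$\operatorname{cone}(\epsilon)(V)\simeq C_*\big(\mathcal Q(V);\,Q\mapsto L(E/Q)\big)[2].$$

By Proposition 5.1, $\operatorname{cone}(\epsilon)[-1]$ has homology only in degrees $\ge g+1$. By Step 1, $T$ lives in degrees $\le2q$. As $g\ge2q$, it follows that
$$\operatorname{Hom}_{D(\mathcal F)}\big(\operatorname{cone}(\epsilon)[-1],T\big)=0 .$$
Hence $\gamma\circ\Phi(s)=\sigma\circ\epsilon$ for some $\sigma\colon L[2]\to T$. Then
$$\bar h\circ\sigma\circ\epsilon=\epsilon\circ\Phi(h\circ s)=m\,\epsilon .$$
The map $\epsilon$ is surjective on $H_2$, and an endomorphism of $L[2]$ is determined by its effect on $H_2$. So $\bar h\circ\sigma=m$.

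**Step 3: there is a natural transformation $\ell\colon L\to P$ whose composite with $P\to L$ is $m$.**

We use the sum–diagonal adjunction, as in the standard proof of Pirashvili's vanishing lemma (see [FFPS]). The functor $\tau_n(V)=V^n$ on $\mathcal F$ is adjoint to itself. So precomposition with $\tau_n$ is an exact functor adjoint to itself. Since $L$ is additive,
$$\operatorname{Ext}^*(L,P\circ\tau_n)\cong\operatorname{Ext}^*(L\circ\tau_n,P)\cong\operatorname{Ext}^*(L,P)^n .$$
This isomorphism is induced by the $n$ projections $V^n\to V$.

The $n$ inclusions $V\to V^n$ give a map $P^n\to P\circ\tau_n$. Its composite with the projections is the identity, because $P(0)=0$. So this map also induces an isomorphism on $\operatorname{Ext}^*(L,-)$.

Again because $P(0)=0$, these maps assemble to a map of simplicial functors
$$P(V)\otimes\tilde{\mathbb Z}[S^2]\longrightarrow P\big(V\otimes\tilde{\mathbb Z}[S^2]\big).$$
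Normalizing gives a map $\iota\colon P[2]\to T$, and $\bar h\circ\iota$ is the projection $P[2]\to L[2]$.

Normalized chains are natural direct summands of unnormalized chains. So $\iota$ induces an isomorphism on $\operatorname{Ext}^*(L,-)$ in each degree. Both complexes are bounded, so $\iota$ induces an isomorphism
$$\operatorname{Hom}(L,P)=\operatorname{Hom}_{D(\mathcal F)}(L[2],P[2])\xrightarrow{\ \sim\ }\operatorname{Hom}_{D(\mathcal F)}(L[2],T).$$
Take $\ell$ to be the preimage of $\sigma$.

**Step 4: the logarithm.** Using (3) for $V=R$, write
$$\ell(1)=\lambda(x)=c_1x+c_2x^2+\dots+c_qx^q,\qquad c_j\in\Lambda .$$
By Step 3, $c_1=m$.

Apply naturality to the three maps $R\to R^2$ that send $1$ to $e_1$, $e_2$ and $e_1+e_2$. Since $\ell$ is additive, we obtain
$$\lambda(x+y+xy)\equiv\lambda(x)+\lambda(y)\pmod{(x,y)^{q+1}}.$$
For $1\le j\le q-1$, the coefficient of $x^jy$ gives
$$(j+1)\,c_{j+1}+j\,c_j=0 .$$
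By induction, $q\,c_q=(-1)^{q-1}c_1=(-1)^{q-1}m$ in $\Lambda=\mathbb Z/q$. The left side is zero, so $q\mid m$.

This proves Proposition B, and with it Theorem 1. ∎
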